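# Exact bounds on meson loop effects in the lattice NJL model at zero and non-zero temperature

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the two-flavor Nambu–Jona-Lasinio model with a lattice cutoff, without truncating the meson loops. The quark kinetic term and the Pauli principle alone are shown to imply an infrared bound on the exact $\sigma$ and pion propagators. From this we prove that the $1/N_c$-expansion scheme, so far a formal prescription, gives the true next-to-leading order of the model. It reproduces the quark condensate and the Euclidean polarization functions in the $\sigma$, $\pi$ and $\rho$ channels up to terms suppressed by $N_c^{-11/10}$ relative to the leading order. The estimate is uniform in temperature and current quark mass as long as the Hartree mass stays away from zero. In particular, $SU(2)_L\times SU(2)_R$ is spontaneously broken at large finite $N_c$. At given non-zero temperature and bounded $N_cg_s$, a pseudo-gap phase is confined to a window of order $1/N_c$ at the Hartree phase boundary. For naive lattice Dirac quarks we prove symmetry breaking already at $N_c=3$, for a set of couplings of positive measure.

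## 1 Introduction

Spontaneous chiral symmetry breaking governs the light hadrons and much of the phase structure of QCD. The Nambu–Jona-Lasinio (NJL) model [1] describes it in terms of quarks. Its standard treatment, Hartree approximation plus RPA, misses both the decay $\rho\to\pi\pi$ and the thermal pion gas. These require meson loops.

Symmetry conserving ways to include meson loops were constructed in Refs. [2,3]. Oertel, Buballa and Wambach [4] compared two of them: a strict $1/N_c$ expansion to next-to-leading order and a local selfconsistent scheme (LSS). Both respect the Goldstone theorem and the Gell-Mann–Oakes–Renner (GOR) relation, and both yield a $T^2$-term in the condensate. However, the LSS has tachyonic intermediate pions unless it is modified, and its phase transition is of first order (see also Ref. [5]). Later work includes a selfconsistent scheme with a second-order transition [6], non-local models [7] and renormalization group flows [8].

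None of these truncations comes with a bound on the neglected terms. Kleinert and Van den Bossche [9] have even argued that fluctuations restore the symmetry for $N_c=3$. The result would be a pseudo-gap phase, in which the meson field has a non-zero modulus but no preferred direction (see also Ref. [10]). The authors of Ref. [4] pointed out that their methods cannot exclude this.

Rigorous results exist for related models. Salmhofer and Seiler [11] proved chiral symmetry breaking for staggered fermions at infinite coupling. Goto and Koma [12] proved the breaking of discrete chiral and continuous flavor symmetries in Hamiltonian models at strong coupling. Both proofs draw an infrared bound [13] from a *nearest-neighbor* interaction of fermion bilinears. The NJL interaction is local and supplies no such term. For local interactions, symmetry breaking has been proved in the two-dimensional Gross–Neveu model with many flavors [14,15]. There the symmetry is discrete and Goldstone bosons are absent.

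In the present paper we derive an infrared bound from the *kinetic* term of the quarks. This allows us to treat the local interaction with its continuous chiral symmetry, and to prove that the diagrams of the $1/N_c$-expansion scheme of Ref. [4] give the exact next-to-leading order. To our knowledge neither the symmetry breaking nor the remainder estimate has been established before. We use a lattice cutoff, because the regularization of Ref. [4] is specified loop by loop and does not preserve positivity.

Sec. 2 introduces the model and states the main result. The non-perturbative bounds are derived in Sec. 3 and applied to chiral symmetry breaking in Sec. 4. The main result is proved in Sec. 5. Sec. 6 deals with the condensate at non-zero temperature, and Sec. 7 contains our conclusions.

## 2 The model in leading and next-to-leading order

### 2.1 Lattice action and bosonization

We take a periodic lattice of unit spacing with $V=L^3N_t$ sites, where $L,N_t\ge4$ are even. The temperature is $T=1/N_t$, and $T=0$ means $N_t=L\to\infty$. The staggered quark field $\chi$ has two flavors and $N$ colors. The action is

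$$
\mathcal S=\bar\chi\mathcal D\chi+m_0\sum_xM_0(x)-g_s\sum_x\sum_{a=0}^3M_a(x)^2,\qquad M_a(x)=\bar\chi(x)\Gamma_a(x)\chi(x). \tag{2.1}
$$

Here $\Gamma=(1,i\varepsilon(x)\vec\tau)$ and $\varepsilon(x)=(-1)^{x_1+\dots+x_4}$. The non-zero elements of $\mathcal D$ are $\mathcal D_{x,x+\hat\mu}=-\mathcal D_{x+\hat\mu,x}=\eta_\mu(x)/2$. The signs $\eta_\mu$ multiply to $-1$ around each plaquette and along each straight line winding around the lattice, so the quarks are antiperiodic. For $m_0=0$ the action has an exact $SU(2)_L\times SU(2)_R$ symmetry, under which $M_a$ rotates as a four-vector (cf. Ref. [16]).

With $\lambda=4Ng_s$ and $e_0=(1,\vec0)$, bosonization gives

$$
Z=\Big(\frac N{\pi\lambda}\Big)^{2V}\!\int d\Phi\,e^{-NI(\Phi)},\qquad I=\frac1\lambda\sum_x|\Phi_x-m_0e_0|^2-\ln\det K,\qquad K=\mathcal D+\Phi\cdot\Gamma . \tag{2.2}
$$

The $2\times2$ flavor blocks of $K$ are quaternions. Hence $\det K\ge0$, and Eq. (2.2) defines a probability measure. We write $\|X\|_k=\langle|X|^k\rangle^{1/k}$ and $\langle X;Y\rangle=\langle XY\rangle-\langle X\rangle\langle Y\rangle$.

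Since $\varepsilon K^\dagger\varepsilon=\mathcal D+\Phi\cdot\Gamma^\dagger$, the determinant is unchanged by $\Gamma\to\Gamma^\dagger$. The measure is therefore translation invariant. It also describes the NJL Lagrangian with $N_c$ colors of four-component Dirac quarks, vertices $(1,i\gamma_5\vec\tau)$ and the naive lattice derivative. Indeed, spin diagonalization [17] turns each Dirac color into two staggered colors with $\Gamma$ and two with $\Gamma^\dagger$. Thus $N=N_c$ for staggered quarks and $N=4N_c$ for naive Dirac quarks. Both versions contain the usual doublers.

Completing the square in Eq. (2.2) gives

$$
\langle e^{(j,\Phi-m_0e_0)}\rangle=e^{g_s(j,j)}\langle e^{-2g_s(j,M)}\rangle,\qquad \langle\bar\chi\chi\rangle=-\frac{\phi-m_0}{2g_s},\qquad \phi\equiv\langle\Phi_0(x)\rangle . \tag{2.3}
$$

We take $L\to\infty$ first and the chiral limit afterwards. As recalled in App. A, for all but countably many $m_0>0$ the average $\bar\Phi=V^{-1}\sum_x\Phi_x$ converges to $\phi e_0$ in every moment. We use only these values of $m_0$.

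Except in Sec. 4.2, asymptotic estimates refer to $N\ge4$, $m_0\le1$ and $\lambda$ in a fixed compact subset of $(0,\infty)$. Positive constants $c,C$, and those implied by $O(\cdot)$, do not depend on $N$, $T$, $m_0$ or lattice positions unless stated otherwise.

### 2.2 Hartree approximation and RPA

Let $\int_k$ and $\int_p$ be the normalized Brillouin-zone averages over quark and meson momenta. We set $\omega_k^2=\sum_\mu\sin^2k_\mu$ and $\hat p^2=2\sum_\mu(1-\cos p_\mu)$. For a constant field $re_0$ one has $I=VU(r)$, where

$$
U(r)=\frac{(r-m_0)^2}\lambda-f(r),\qquad f(r)=\int_k\ln(r^2+\omega_k^2),\qquad J(r)\equiv\frac{df}{dr^2}=\int_k\frac1{r^2+\omega_k^2}. \tag{2.4}
$$

As a function of $r^2$, $U$ is convex, with second derivative at least $(r^2+4)^{-2}$. Its minimum defines the Hartree mass $m$, which obeys $m=m_0+\lambda mJ(m)$. In the chiral limit $m>0$ precisely if $\lambda J(0)>1$.

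For the rest of this section we assume $m\ge m_*$ for some fixed $m_*>0$, on which the constants may depend. The quark propagator is $S=(\mathcal D+m)^{-1}=(m-\mathcal D)(m^2-\mathcal D^2)^{-1}$. The matrix $m^2-\mathcal D^2$ has diagonal $m^2+2$, and the moduli of the other entries in a row add up to at most 2. Therefore

$$
\sum_y|S_{xy}|\le\frac{m+4}{m^2},\qquad S_{yx}=\varepsilon(x)\varepsilon(y)S_{xy},\qquad\sum_yS_{xy}^2=J(m). \tag{2.5}
$$

The Hessian of $I$ at $me_0$ is diagonal in $a$, with

$$
H_\sigma(x)=\frac2\lambda\big[\delta_{x0}+\varepsilon(x)P(x)\big],\qquad H_\pi(x)=\frac2\lambda\big[\delta_{x0}-P(x)\big],\qquad P(x-y)=\lambda S_{xy}^2 . \tag{2.6}
$$

The RPA propagators are $D_a/N$, where $D_a=H_a^{-1}$.

Note that $P\ge0$ and $\sum_xP(x)=1-m_0/m\le1$. Moreover $P(0)=\lambda m^2J(m)^2\ge c$. Also $P(\hat\mu)\ge c$, because $|S_{x,x+\hat\mu}|=\int_k\sin^2k_\mu/(m^2+\omega_k^2)\ge1/(2m^2+8)$. The Fourier transform thus satisfies $1-\tilde P\ge c\hat p^2$ and $1+\tilde P\ge2P(0)$, so that $|\tilde P|\le e^{-c\hat p^2}$.

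The three spatial integrations give $\int_pe^{-s\hat p^2}\le\min(1,Cs^{-3/2})$ at any temperature. Integrating over $s$, and using a Neumann series for $D_\sigma$, we obtain

$$
W_T\equiv\int_p\frac1{\hat p^2}\le C,\qquad\int_p\frac{|\tilde P(p)|^n}{\hat p^2}\le\frac C{\sqrt n},\qquad\sum_x|D_\sigma(x)|\le\frac\lambda{4P(0)} . \tag{2.7}
$$

### 2.3 Next-to-leading order corrections

Let $\langle\cdot\rangle_0$ be the Gaussian average over a field $\zeta_a$ with mean zero and covariance $D_a$. Inside traces $\zeta$ stands for $\zeta\cdot\Gamma$. An external vertex $A$ is either $\Gamma_a$ at one site or the isovector current on one link,

$$
A=\tfrac i2\,\eta_\mu(x)\,\tau_b\,\big(|x\rangle\langle x+\hat\mu|+|x+\hat\mu\rangle\langle x|\big). \tag{2.8}
$$

The tadpole and the four polarization diagrams of Ref. [4], with intermediate pions and $\sigma$-mesons as in that reference, read

$$
\begin{aligned}
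\delta m&=\tilde H_\sigma(0)^{-1}\,\langle{\rm tr}\,(S\zeta S\zeta S)_{xx}\rangle_0,\\
\delta\Pi^{(a)}&=\langle{\rm Tr}(AS\zeta S\zeta S)\,;{\rm Tr}(A'S\zeta S\zeta S)\rangle_0,\\
\delta\Pi^{(b)}&=-\langle{\rm Tr}(AS\zeta S\zeta SA'S)+{\rm Tr}(ASA'S\zeta S\zeta S)\rangle_0,\\
\delta\Pi^{(c)}&=-\langle{\rm Tr}(AS\zeta SA'S\zeta S)\rangle_0,\\
\delta\Pi^{(d)}&=\delta m\,\big[{\rm Tr}(AS^2A'S)+{\rm Tr}(ASA'S^2)\big].
\end{aligned}\tag{2.9}
$$

Here tr runs over flavor, and Tr over flavor and sites.

We compare these diagrams with the *exact* correction $\delta\Pi$ to the RPA. In the $\rho$ channel and in the $\sigma,\pi$ channels, respectively, it is defined by

$$
\langle\bar\chi A\chi\,;\bar\chi A'\chi\rangle=-N\,{\rm Tr}(ASA'S)+\delta\Pi,\qquad N^2H_a\mathcal C_aH_a=NH_a+\delta\Pi, \tag{2.10}
$$

where $\mathcal C_a(x-y)=\langle\Phi_a(x);\Phi_a(y)\rangle$ is the full meson propagator. The second relation is the amputated form of $\mathcal C=D/N+D\,\delta\Pi\,D/N^2$.

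**Our main result is that, for $m\ge m_*$,**

$$
\phi=m+\frac{\delta m}N+O(N^{-11/10}),\qquad\delta\Pi=\sum_{k=a,b,c,d}\delta\Pi^{(k)}+O(N^{-1/10}). \tag{2.11}
$$

The remainders are uniform in $T$, in $m_0$ and in the positions of the vertices. They therefore hold in the chiral limit as well, where the intermediate pions are massless.

## 3 Non-perturbative bounds

The bounds (3.5), (3.6) and (3.8) below hold in finite volume for every $N\ge1$, $g_s>0$ and $m_0$.

### 3.1 Reflection positivity

We use the link reflection of Osterwalder and Seiler [18] (see also Refs. [11,15]), written in a form which makes the Pauli principle explicit.

Choose a direction $\mu$, of length $L_\mu$. Let $\theta$ be the reflection $x_\mu\to1-x_\mu$, and let $\Lambda_+$ be the half $1\le x_\mu\le L_\mu/2$. Sign changes $(\chi,\bar\chi)(x)\to\pm(\chi,\bar\chi)(x)$ leave $M_a$ invariant. With their help we arrange that $\eta_\mu=1$, except for $\eta_\mu=-1$ at $x_\mu=L_\mu/2$, and that the other $\eta_\nu$ depend on $x_\mu$ through a factor $(-1)^{x_\mu}$.

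Define an antilinear, order-reversing map by $\Theta\chi(x)=-\bar\chi(\theta x)$ and $\Theta\bar\chi(x)=-\chi(\theta x)$. For any flavor matrix $X$,

$$
\Theta\big[\bar\chi(x)X\chi(y)\big]=\bar\chi(\theta y)X^\dagger\chi(\theta x).
$$

Both $\varepsilon$ and $\eta_{\nu\ne\mu}$ change sign under $\theta$. Hence $\Theta M_a(x)=M_a(\theta x)$, and

$$
-\mathcal S=-\mathcal S_+-\Theta\mathcal S_++\tfrac12\sum_\alpha(\Theta\psi_\alpha)\psi_\alpha . \tag{3.1}
$$

Here $\mathcal S_+$ contains the terms inside $\Lambda_+$. The $\psi_\alpha$ are all components of $\chi$ and $\bar\chi$ in the two boundary layers of $\Lambda_+$.

For an index set $\mathcal A$ let $\psi_{\mathcal A}$ be the ordered product. To a polynomial $F$ in the fields of $\Lambda_+$ we assign the Fock-space vector with components $\hat F_{\mathcal A}=2^{-|\mathcal A|/2}\int_+\psi_{\mathcal A}F$, where $\int_+$ is the Berezin integral over $\Lambda_+$. The exponential of the last term of Eq. (3.1) equals $\sum_{\mathcal A}2^{-|\mathcal A|}(\Theta\psi_{\mathcal A})\psi_{\mathcal A}$. For even $F$ and $G$ we therefore have

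$$
\int(\Theta F)\,e^{\frac12\sum_\alpha(\Theta\psi_\alpha)\psi_\alpha}\,G=\sum_{\mathcal A}\hat F_{\mathcal A}^*\,\hat G_{\mathcal A}. \tag{3.2}
$$

The $\mathcal A$-component of $\widehat{\psi_\alpha G}$ vanishes if $\alpha\in\mathcal A$. Otherwise it is $\pm\sqrt2\,\hat G_{\mathcal A\cup\{\alpha\}}$, with the sign needed to reorder $\psi_{\mathcal A}\psi_\alpha$. Thus multiplication by $\psi_\alpha$ acts as $\sqrt2\,c_\alpha$, where $c_\alpha$ is a canonical fermionic annihilation operator.

### 3.2 Mesonic fluctuations

Consider a link which crosses the reflection plane, with end point $x\in\Lambda_+$. Insert the factor $\exp\{h\cdot[M(x)-M(\theta x)]\}$, $h\in\mathbb R^4$, into Eq. (3.2). It becomes the operator $e^{-B^\dagger}e^B$, where $B$ represents $h\cdot M(x)$.

The matrix $h\cdot\Gamma$ is $|h|$ times a unitary matrix. After a unitary change of modes we thus have $B=s\sum_{i=1}^{2N}b_i$ with $s=2|h|$, where the $b_i$ annihilate disjoint pairs of fermions. They commute, and $b_i^2=0$. Hence $e^{-B^\dagger}e^B=\prod_i(1-sb_i^\dagger)(1+sb_i)$.

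Each factor is the identity on the singly occupied states of its pair. On the empty and the doubly occupied state it is

$$
\begin{pmatrix}1&s\\-s&1-s^2\end{pmatrix}.
$$

This matrix has determinant 1, and its squared entries add up to $2+s^4$. Its singular values are therefore $e^{\pm\kappa}$ with $2\sinh\kappa=s^2$. Since $\kappa\le s^2/2$,

$$
\big\|e^{-B^\dagger}e^B\big\|\le e^{4N|h|^2}. \tag{3.3}
$$

This is the key estimate: the exponent has no term linear in $|h|$.

We now follow the maximization argument of Ref. [19]. Assign a vector $h_\ell$ to every oriented link, let $\nabla_\ell M$ be the difference of $M$ along the link, and define

$$
Y(h)=e^{-4N\sum_\ell|h_\ell|^2}\Big\langle\exp\sum_\ell h_\ell\cdot\nabla_\ell M\Big\rangle .
$$

Eqs. (3.2) and (3.3) and the Cauchy–Schwarz inequality give

$$
|Y(h)|^2\le Y(h^+)\,Y(h^-). \tag{3.4}
$$

Here $h^\pm$ agrees with $h$ in one half, is its mirror image in the other half, and vanishes on all crossing links.

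Since $Y$ is a polynomial times a Gaussian, $|Y|$ has a maximum. Among the maximizers choose one with the largest number of vanishing $h_\ell$. If some $h_\ell\ne0$, apply Eq. (3.4) with a plane cutting $\ell$. Then both $h^\pm$ are maximizers, and one of them has more vanishing entries than $h$. This is a contradiction, so $|Y(h)|\le Y(0)=1$.

For a real source with $\sum_xj_x=0$ we choose $h=\nabla(-\Delta)^{-1}j$, where $\Delta$ is the lattice Laplacian, and find

$$
\langle e^{(j,M)}\rangle\le e^{4N(j,(-\Delta)^{-1}j)},\qquad G_a(p)\equiv\sum_xe^{ipx}\langle M_a(0);M_a(x)\rangle\le\frac{8N}{\hat p^2}\quad(p\ne0). \tag{3.5}
$$

The second inequality is the second order in $j$ of the first. With Eq. (2.3) we obtain for the meson fields

$$
\langle e^{(j,\Phi)}\rangle\le\exp\Big\{\frac1{2N}\Big(j,\Big[\frac\lambda2+\frac{2\lambda^2}{-\Delta}\Big]j\Big)\Big\},\qquad0\le\tilde{\mathcal C}_a(p)\le\frac1N\Big(\frac\lambda2+\frac{2\lambda^2}{\hat p^2}\Big). \tag{3.6}
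$$

In particular, the exact propagators have no tachyonic poles.

Taking $j_y\propto\delta_{xy}-1/V$ shows that $\Phi_x-\bar\Phi$ has Gaussian tails. For $L\to\infty$ it follows that

$$
\|\Phi_x-\phi e_0\|_k\le\frac{C_k}{\sqrt N},\qquad0\le\langle|\Phi_x|^2\rangle-\phi^2\le\frac{2\lambda+8\lambda^2W_T}N . \tag{3.7}
$$

The second relation limits the amount by which the modulus of the field can exceed the order parameter. This is the quantity at issue in the pseudo-gap scenario.

### 3.3 The quark propagator in the fluctuating field

The same method controls $K^{-1}$, although $K$ may have arbitrarily small eigenvalues. Let $O$ be a monomial which is even at every site, normalized with a factor $2^{-1/2}$ for each quark field. Its factors next to a reflection plane act as operators of norm at most 1. Hence $|\langle O\rangle|^2\le\langle O^+\rangle\langle O^-\rangle$, where $O^\pm$ are the two reflected monomials with those factors removed.

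Among the maximizers of $|\langle O\rangle|$ choose one which occupies the fewest sites. Reflecting next to an occupied site would produce a maximizer with fewer sites. Hence $|\langle O\rangle|\le1$.

Now take the product of $\chi_1(x)\chi_2(x)\bar\chi_2(y)\bar\chi_1(y)$ over all colors, where the index denotes flavor. Each color contributes the determinant of the quaternion $K^{-1}_{xy}$, which is its squared norm. We conclude that

$$
\|K^{-1}_{xy}\|_{2N}\le2\qquad\text{for all }x,y . \tag{3.8}
$$

## 4 Spontaneous breaking of chiral symmetry

### 4.1 Large number of colors

Let $R^2=V^{-1}\sum_x|\Phi_x|^2$. In App. B we show that

$$
\ln\det K\le Vf(R),\qquad Z\ge e^{-NVU(m)} . \tag{4.1}
$$

Since $\bar\Phi_0\le R$, the first inequality gives $I\ge VU(R)$. Put $X=U(R)-U(m)$, so that $X\ge0$ and $X\ge R^2/2\lambda-C$. By Jensen's inequality,

$$
e^{(N-1)V\langle X\rangle}\le\langle e^{(N-1)VX}\rangle\le\Big(\frac N{\pi\lambda}\Big)^{2V}\int d\Phi\,e^{-VX}\le(CN^2)^V . \tag{4.2}
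$$

Thus $\langle X\rangle\le C\ln N/N$. The convexity of $U$ in $r^2$ implies $X\ge c\min(|R^2-m^2|^2,|R^2-m^2|)$. Combining this with Eq. (3.7) we find

$$
|\phi^2-m^2|\le C\sqrt{\ln N/N}. \tag{4.3}
$$

No lower bound on $m$ was needed here, and the estimate survives the limit $m_0\to0$. Wherever the Hartree approximation breaks chiral symmetry, the exact model therefore does so for all sufficiently large $N$.

### 4.2 Three colors

For small $N$ we derive a sum rule with explicit constants. Let $m_0=0$, and let $W^{(L)}=V^{-1}\sum_{p\ne0}1/\hat p^2$, which tends to $W_T$. Eqs. (2.2) and (3.6) give

$$
\frac1V\frac{d\ln Z}{d\lambda}=\frac N{\lambda^2}\langle R^2\rangle-\frac2\lambda\le\frac N{\lambda^2}\langle|\bar\Phi|^2\rangle+8W^{(L)} . \tag{4.4}
$$

We integrate from a small $\lambda_0$ to $\lambda_1=N/(8W_T)$. At the end points,

$$
\frac{\ln Z(\lambda_0)}V\le Nf(0)-2\ln[1-\lambda_0J(0)],\qquad\frac{\ln Z(\lambda_1)}V\ge\ln(N+1)!+N\ln\frac{\lambda_1}N . \tag{4.5}
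$$

The first bound follows from Eq. (4.1) and $f(R)\le f(0)+J(0)R^2$. The second is derived in App. B.

By Eq. (4.2), $\langle|\bar\Phi|^2\rangle\le\langle R^2\rangle$ is bounded on $[\lambda_0,\lambda_1]$ uniformly in $L$. By App. A, its upper limit as $L\to\infty$ is at most $\phi^2$, taken in the chiral limit. Applying Fatou's lemma and then letting $\lambda_0\to0$, we arrive at

$$
\int_0^{\lambda_1}\frac{d\lambda}{\lambda^2}\,\phi^2\;\ge\;\frac{\ln(N+1)!}N-1-\ln(8W_T)-f(0). \tag{4.6}
$$

At $T=0$ both constants are determined by the return probabilities $w_n$ of the simple random walk on $\mathbb Z^4$. One has $8W_0=\sum_{n\ge0}w_n=1.2394\ldots$ [20], so $\ln(8W_0)<0.2152$. With $w_2=1/8$ and $w_4=21/512$,

$$
f(0)=\ln2-\sum_{n\ge1}\frac{w_n}n\le\ln2-\frac1{16}-\frac{21}{2048}<0.6204 .
$$

The first term on the r.h.s. of Eq. (4.6) increases with $N$ and exceeds $1.8793$ at $N=12$. Hence

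$$
\int_0^{\lambda_1}\frac{d\lambda}{\lambda^2}\,\phi^2>0.043\qquad\text{for }N\ge12 . \tag{4.7}
$$

The value $N=12$ corresponds to naive Dirac quarks with $N_c=3$. In that model chiral symmetry is thus broken for a set of couplings $g_s<1/(32W_0)\approx0.20$ of positive measure. The same holds at all sufficiently low temperatures, since $W_T$ and $f(0)$ converge as $T\to0$.

The absence of symmetry breaking at $N_c=3$ claimed in Ref. [9] therefore cannot hold independently of the regularization. Our argument does not locate the couplings in question, and it does not cover three staggered colors.

### 4.3 Goldstone theorem and GOR relation

If the current mass is promoted to a four-vector, $Z$ depends only on its length. The transverse second derivative of $\ln Z$ then gives the exact Ward identity $G_\pi(0)=-\langle\bar\chi\chi\rangle/m_0$. In the broken phase this diverges as $m_0\to0$, and Eq. (3.5) yields

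$$
\frac{G_\pi(p)}{G_\pi(0)}\le\frac1{\hat p^2}\,\frac{8Nm_0}{|\langle\bar\chi\chi\rangle|} . \tag{4.8}
$$

The squared width of the pion peak at $p=0$, which for a single pole is $m_\pi^2$, thus vanishes at least linearly in $m_0$. This is the GOR scaling in the form of an inequality, with all meson loops included.

## 5 Validity of the $1/N_c$-expansion scheme

We now prove Eq. (2.11), assuming $m\ge m_*$ and $N$ large. The idea of combining an infrared bound with integration by parts comes from the low-temperature expansion of classical spin systems [21,22]. The additional difficulty here is the non-local and singular quark determinant, which is handled by Eq. (3.8).

### 5.1 The exact gap equation

Integration by parts gives, with $\partial_\alpha=\partial/\partial\Phi_a(x)$,

$$
\langle F\,\partial_\alpha I\rangle=\frac1N\langle\partial_\alpha F\rangle . \tag{5.1}
$$

We use this only for $F$ polynomial in $\Phi$ and at most linear in $K^{-1}$. Then $F\det^NK$ is a polynomial, and the zeros of the determinant cause no problem.

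For a reference mass $r$ put $S=(\mathcal D+r)^{-1}$ and $\xi=\Phi-re_0$. Suppose that $\sum_y|S_{xy}|\le C$ and $\|\xi_x\|_k\le C_kN^{-1/2}$ for all $k$. The resolvent identity, Hölder's inequality and Eq. (3.8) give

$$
K^{-1}=\sum_{i=0}^{n-1}(-S\xi)^iS+(-S\xi)^nK^{-1},\qquad\big\|[(S\xi)^nK^{-1}]_{xy}\big\|_4\le C_nN^{-n/2}. \tag{5.2}
$$

First take $r=\phi$. This is allowed by Eqs. (2.5) and (3.7), since $\phi\ge m_*/2$ by Eq. (4.3). For $F=1$, Eq. (5.1) is the exact gap equation

$$
\frac2\lambda(\phi-m_0)=\langle{\rm tr}\,K^{-1}_{xx}\rangle=2\phi J(\phi)+O(1/N). \tag{5.3}
$$

The term linear in $\xi$ has dropped out because $\langle\xi\rangle=0$. Thus $U'(\phi)=O(1/N)$, and the convexity of $U$ in $r^2$ gives $\phi=m+O(1/N)$.

Consequently Eq. (5.2) also holds for $r=m$, which we use for the rest of this section. We define

$$
Q_A={\rm Tr}\,A(K^{-1}-S+S\xi S)={\rm Tr}(AS\xi S\xi K^{-1}),\qquad\|Q_A\|_2\le C/N, \tag{5.4}
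$$

and write $Q_\alpha$ if $A=\Gamma_a(x)$. Since $me_0$ is a stationary point of $I$,

$$
\partial_\alpha I=(H\xi)_\alpha-Q_\alpha . \tag{5.5}
$$

### 5.2 Meson loops

Let $\zeta=\sqrt N\xi$, and let $F$ be a monomial of fixed degree in $\zeta$ at arbitrary sites. Eqs. (5.1), (5.4) and (5.5) give

$$
\langle(H\zeta)_a(y)\,F\rangle=\Big\langle\frac{\partial F}{\partial\zeta_a(y)}\Big\rangle+O(N^{-1/2}), \tag{5.6}
$$

uniformly in all positions. For the $\sigma$-meson we can apply $D_\sigma$ to this equation, since $D_\sigma$ is summable.

For the pion this fails in the chiral limit. Instead we use the identity

$$
\zeta_a=P^n\zeta_a+D^{(n)}H_\pi\zeta_a,\qquad D^{(n)}=\frac\lambda2\sum_{i=0}^{n-1}P^i , \tag{5.7}
$$

where powers of $P$ are convolutions. Three errors arise:

- By Eqs. (3.6) and (2.7), $\|(P^n\zeta_a)(x)\|_2^2\le C\int_p|\tilde P|^{2n}/\hat p^2\le Cn^{-1/2}$. The zero mode does not contribute for $L\to\infty$ (App. A). The first term of Eq. (5.7) thus adds $O(n^{-1/4})$ to $\langle\zeta_a(x)F\rangle$.
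- Since $\sum_xD^{(n)}(x)\le\lambda n/2$, the remainder in Eq. (5.6) adds $O(nN^{-1/2})$.
- By Eq. (2.7), $D^{(n)}(x)=D_\pi(x)+O(n^{-1/2})$. This is needed only at the finitely many sites occurring in $F$.

Choosing $n=\lceil N^{2/5}\rceil$ we obtain in all channels

$$
\langle\zeta_a(x)F\rangle=\sum_yD_a(x-y)\Big\langle\frac{\partial F}{\partial\zeta_a(y)}\Big\rangle+O(N^{-1/10}).
$$

This is the recursion of Wick's theorem. By induction on the degree,

$$
\langle F\rangle=\langle F\rangle_0+O(N^{-1/10}), \tag{5.8}
$$

again uniformly in the positions. Eq. (5.8) therefore extends to polynomials with absolutely summable coefficients. By Eq. (2.5), all quark loops below are of this type.

### 5.3 Quark condensate and polarization functions

Taking the expectation value of Eq. (5.5) in the scalar channel, and using Eq. (5.2) with $n=3$, we get

$$
\tilde H_\sigma(0)(\phi-m)=\frac1N\langle{\rm tr}(S\zeta S\zeta S)_{xx}\rangle+O(N^{-3/2}).
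$$

Together with Eq. (5.8) this proves the first part of Eq. (2.11).

For the second part we show that in all channels

$$
\delta\Pi=N^2\langle Q_A;Q_{A'}\rangle-N\big\langle{\rm Tr}(AK^{-1}A'K^{-1})-{\rm Tr}(ASA'S)\big\rangle . \tag{5.9}
$$

In the vector channel, integrating out the quarks gives

$$
\langle\bar\chi A\chi;\bar\chi A'\chi\rangle=N^2\langle{\rm Tr}AK^{-1};{\rm Tr}A'K^{-1}\rangle-N\langle{\rm Tr}(AK^{-1}A'K^{-1})\rangle .
$$

The flavor trace removes ${\rm Tr}(AS)$ and the $\sigma$ part of ${\rm Tr}(AS\xi S)$. The pion part contains $S_{yz}S_{zx}+S_{xz}S_{zy}$ with $y=x+\hat\mu$, which vanishes by Eq. (2.5). Hence ${\rm Tr}AK^{-1}=Q_A$, and Eq. (5.9) follows.

In the $\sigma$ and pion channels we use $H\xi=\partial I+Q$ and $\partial_\beta Q_\alpha=H_{\alpha\beta}-\partial_\alpha\partial_\beta I$. Eq. (5.1) then gives

$$
\langle(H\xi)_\alpha;(H\xi)_\beta\rangle=\frac1N\langle\partial_\alpha\partial_\beta I\rangle+\frac2N\big(H_{\alpha\beta}-\langle\partial_\alpha\partial_\beta I\rangle\big)+\langle Q_\alpha;Q_\beta\rangle .
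$$

Since $\partial_\alpha\partial_\beta I=2\delta_{\alpha\beta}/\lambda+{\rm Tr}(AK^{-1}A'K^{-1})$, this is again Eq. (5.9).

Finally we insert Eq. (5.2) with $n=3$ into Eq. (5.9). Terms with three or more factors $\xi$ in a quark loop contribute $O(N^{-1/2})$. By Eq. (5.8), the first term of Eq. (5.9) yields $\delta\Pi^{(a)}$, which in the vector channel is the two-pion loop. In the second term, the part quadratic in $\xi$ yields $\delta\Pi^{(b)}+\delta\Pi^{(c)}$. The linear part yields $\delta\Pi^{(d)}$, because $N\langle\xi\rangle=\delta m\,e_0+O(N^{-1/10})$. Each replacement costs $O(N^{-1/10})$. This completes the proof of Eq. (2.11).

## 6 Quark condensate at $T\neq0$

In this section we consider the chiral limit.

### 6.1 Low-temperature behavior

Let $\lambda J(0)>1$ at $T=0$. Using $\partial_mS=-S^2$, the tadpole in Eq. (2.9) can be written as

$$
\delta m=-\frac1{2\tilde H_\sigma(0)}\int_p\Big[\frac{\partial_m\tilde H_\sigma(p)}{\tilde H_\sigma(p)}+3\,\frac{\partial_m\tilde H_\pi(p)}{\tilde H_\pi(p)}\Big]. \tag{6.1}
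$$

Since $S$ decays exponentially, $m$ and the quark loops differ from their vacuum values by $O(e^{-c/T})$. For $\tilde H_\pi(p)=2\sum_xS_{0x}^2(1-\cos px)$ this is a relative error, uniformly in $p$. We may therefore use the vacuum integrand.

In vacuum $\tilde H_\pi(p)=zp^2+O(p^4)$ with $z>0$, and the leading-order pion decay constant is $f_\pi^2=Nzm^2$. Furthermore $\partial_m\tilde H_\pi(0)=-2J'(m)=\tilde H_\sigma(0)/m$. The only singular part of the integrand, including the prefactor, is thus $-3/(2mzp^2)$. After it is subtracted with a smooth cutoff, the rest has third derivatives of order $|p|^{-3}$. These are integrable, so the Fourier transform of the rest is $O(|x|^{-3})$.

By Poisson's formula, the Matsubara sum exceeds the integral by the sum of the Fourier transform over the points $x_4=n/T$, $\vec x=0$, $n\ne0$. With $\sum_{n\ne0}T^2/(4\pi^2n^2)=T^2/12$ we get $\delta m(T)-\delta m(0)=-T^2/(8mz)+O(T^3)$. Eq. (2.11) then gives

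$$
\frac{\langle\bar\chi\chi\rangle_T}{\langle\bar\chi\chi\rangle_{T=0}}=1-\frac{T^2}{8f_\pi^2}+O\Big(\frac{T^3}N+e^{-c/T}+N^{-11/10}\Big). \tag{6.2}
$$

The coefficient is the one known from chiral perturbation theory [23] and from the truncated schemes [4,5]. Eq. (6.2) establishes it for the $1/N$ term of the untruncated model.

### 6.2 Vicinity of the phase transition

The expansion scheme cannot describe the transition, but the exact bounds still apply there. We fix $N_t$, on which the constants may now depend, and drop the condition $m\ge m_*$. We will show that

$$
m^2-\frac CN\;\le\;\phi^2\;\le\;m^2+\frac C{N^{2/3}} . \tag{6.3}
$$

Because $\omega_k^2\ge\sin^2\pi T$, the propagator $S=(\mathcal D+\phi)^{-1}$ decays exponentially, uniformly down to $\phi=0$. Hence Eqs. (5.2) and (5.3) hold with $r=\phi$. For $m_0\to0$ they give $\phi\,[1/\lambda-J(\phi)]=O(1/N)$. If $\phi>m$, then $1/\lambda-J(\phi)\ge J(m)-J(\phi)\ge c(\phi^2-m^2)$. Thus $(\phi^2-m^2)^{3/2}\le C/N$, which is the upper bound.

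For the lower bound we use the stability of the exact pion. For any real function $u$ and a pion component $a$, Eq. (5.1) gives

$$
\sum_{x,y}u_xu_y\Big\langle\frac{\partial^2I}{\partial\Phi_a(x)\,\partial\Phi_a(y)}\Big\rangle=N\Big\langle\Big(\sum_xu_x\frac{\partial I}{\partial\Phi_a(x)}\Big)^2\Big\rangle\ge0 . \tag{6.4}
$$

Let $u$ be a time-independent smooth bump of spatial width $\ell=\sqrt N$. Expand both factors $K^{-1}$ on the l.h.s. by Eq. (5.2) with $n=5$, and divide by $(u,u)$.

The term without $\xi$ is at most $2/\lambda-2J(\phi)+C\ell^{-2}$, by Eq. (2.6) evaluated at the mass $\phi$. The linear term vanishes. The other terms without $K^{-1}$ form a matrix whose rows and columns have absolute sums $O(1/N)$. The terms containing $K^{-1}$ are $O(N^{-5/2})$ for each pair $x,y$, and so contribute $O(N^{-5/2}\ell^3)=O(1/N)$. Altogether,

$$
\frac1\lambda-J(\phi)\ge-\frac CN . \tag{6.5}
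$$

If $\phi<m$, the l.h.s. equals $J(m)-J(\phi)\le-c(m^2-\phi^2)$. This proves the lower bound in Eq. (6.3).

At $T>0$ the function $J$ is Lipschitz continuous in $r^2$, so $m^2\ge c\,[\lambda J(0)-1]$. Chiral symmetry is therefore broken as soon as $\lambda J(0)>1+C/N$, whereas the Hartree condition is $\lambda J(0)>1$. Within our range of $\lambda$, a phase with a Hartree gap but no condensate can exist only between these two boundaries. Any jump of $\phi^2$ is at most of order $N^{-2/3}$.

Eq. (6.5) also bears on the tachyons of the LSS. An RPA pion built from quarks of mass $\phi$ is tachyonic whenever the fluctuations lower $\phi$ below $m$. The effect is at most of order $1/N$. By Eq. (3.6) it does not signal an instability of the model.

## 7 Conclusions

We have studied the two-flavor NJL model with a lattice cutoff and with all meson loops included. The basic result is the infrared bound (3.5), which follows from the quark kinetic term and the Pauli principle and holds at any coupling.

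With this bound we proved that the $1/N_c$-expansion scheme of Refs. [2,4] gives the exact next-to-leading order of the condensate and of the Euclidean $\sigma$, $\pi$ and $\rho$ polarization functions. The remainder is uniform down to the chiral limit and to zero temperature. We also proved spontaneous chiral symmetry breaking at large $N_c$ and, for naive Dirac quarks, at $N_c=3$. At large $N_c$ the pseudo-gap phase left open in Ref. [4] is excluded except near the Hartree phase boundary. That statement concerns bounded $N_cg_s$; at much stronger coupling, related lattice models are known to have symmetric phases [24].

Several questions remain. We have not evaluated the constants in Eq. (2.11), so it gives no numerical error for $N_c=3$, and its exponent is presumably not optimal. Our estimates are Euclidean and do not control pole masses, decay widths or $f_\pi$ at next-to-leading order. They do not apply to the Pauli–Villars regularization used in the fits of Ref. [4]. Finally, Eq. (6.3) limits the size of a possible discontinuity but does not decide the order of the transition.

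## Appendix A: Thermodynamic limit

We recall a standard convexity argument [25]. The function

$$
q_L(\beta,h)=\frac1V\ln\int d\Phi\;e^{-\beta VR^2+Vh\cdot\bar\Phi}\,{\det}^NK
$$

is convex in $(\beta,h)\in(0,\infty)\times\mathbb R^4$ and depends on $h$ only through $|h|$. Our model has $\beta=N/\lambda$ and $h=2Nm_0e_0/\lambda$. By Eq. (4.1), $q_L$ is locally bounded uniformly in $L$. It therefore converges along a subsequence to a convex function $q$. Our results hold along any such subsequence, and for every limit point of the correlation functions.

For a unit vector $e$ and $t>0$ one has $\langle e^{tVe\cdot\bar\Phi}\rangle=e^{V[q_L(h+te)-q_L(h)]}$. By Markov's inequality, $e\cdot\bar\Phi$ exceeds the one-sided derivative of $q$ in the direction $e$ by a fixed amount only with probability exponentially small in $V$. The same formula bounds all moments of $\bar\Phi$.

For all but countably many $|h|>0$, $q$ is differentiable in $h$, and hence $\bar\Phi\to\phi e_0$ in every moment. At $h=0$ the one-sided derivative in every direction is $\lim_{m_0\to0}\phi$. Using a finite net of directions gives $\limsup_L\langle|\bar\Phi|^2\rangle\le\lim_{m_0\to0}\phi^2$.

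## Appendix B: Bounds on the quark determinant

Let $E=R^2-\mathcal D^2$. Concavity of ${\rm Tr}\ln$ gives

$$
\ln\det K=\tfrac12{\rm Tr}\ln K^\dagger K\le\tfrac12{\rm Tr}\ln E+\tfrac12{\rm Tr}\,E^{-1}(K^\dagger K-E). \tag{B.1}
$$

The difference $K^\dagger K-E$ consists of the diagonal part $|\Phi_x|^2-R^2$ and of terms connecting even with odd sites. The matrix $E^{-1}$ has constant diagonal and does not connect even with odd sites. The last trace therefore vanishes, which proves $\ln\det K\le Vf(R)$.

For the lower bounds let $K^{(x)}$ be $K$ with the site $x$ removed. It is invertible for a constant field $re_0$ with $r>0$, and hence almost everywhere. The Schur complement is a quaternion, so

$$
\det K=|\Phi_x+v_x|^2\det K^{(x)}, \tag{B.2}
$$

where $v_x\in\mathbb R^4$ does not depend on $\Phi_x$. Since $\ln|\cdot|^2$ is subharmonic on $\mathbb R^4$, $\ln\det K$ is subharmonic in each $\Phi_x$.

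Now $Z$ is a Gaussian average of $\det^NK$. Shift the center of the Gaussian from $m_0e_0$ to $re_0$ and apply Jensen's inequality. This gives

$$
\ln Z\ge-NV\frac{(r-m_0)^2}\lambda+N\,\overline{\ln\det K},
$$

where the bar denotes the shifted average. Using subharmonicity at one site after another, we get $\overline{\ln\det K}\ge Vf(r)$. Hence $Z\ge e^{-NVU(r)}$ for all $r>0$, and Eq. (4.1) follows.

For $m_0=0$ we instead average Eq. (B.2) over the direction of $\Phi_x$. The average of $|\Phi_x+v_x|^2$ is $|\Phi_x|^2+|v_x|^2$, so that of $|\Phi_x+v_x|^{2N}$ is at least $|\Phi_x|^{2N}$. Removing the sites one by one gives

$$
Z\ge\Big[\Big(\frac N{\pi\lambda}\Big)^2\int d^4\Phi\;e^{-N|\Phi|^2/\lambda}|\Phi|^{2N}\Big]^V=\Big[(N+1)!\,\Big(\frac\lambda N\Big)^N\Big]^V, \tag{B.3}
$$

which is the second bound in Eq. (4.5).

## References

[1] Y. Nambu and G. Jona-Lasinio, Phys. Rev. 122 (1961) 345; 124 (1961) 246.

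[2] V. Dmitrašinović, H.-J. Schulze, R. Tegen and R.H. Lemmer, Ann. Phys. 238 (1995) 332.

[3] E.N. Nikolov, W. Broniowski, C.V. Christov, G. Ripka and K. Goeke, Nucl. Phys. A 608 (1996) 411.

[4] M. Oertel, M. Buballa and J. Wambach, Phys. Atom. Nucl. 64 (2001) 698, hep-ph/0008131.

[5] W. Florkowski and W. Broniowski, Phys. Lett. B 386 (1996) 62.

[6] D. Müller, M. Buballa and J. Wambach, Phys. Rev. D 81 (2010) 094022.

[7] A.E. Radzhabov, D. Blaschke, M. Buballa and M.K. Volkov, arXiv:1012.0664.

[8] J. Berges, N. Tetradis and C. Wetterich, Phys. Rep. 363 (2002) 223.

[9] H. Kleinert and B. Van den Bossche, hep-ph/9907274; hep-ph/9908284.

[10] E. Babaev, hep-ph/0006087.

[11] M. Salmhofer and E. Seiler, Commun. Math. Phys. 139 (1991) 395.

[12] Y. Goto and T. Koma, arXiv:2209.06031; arXiv:2310.15922.

[13] J. Fröhlich, B. Simon and T. Spencer, Commun. Math. Phys. 50 (1976) 79.

[14] C. Kopper, J. Magnen and V. Rivasseau, Commun. Math. Phys. 169 (1995) 121.

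[15] S. Fabbri and L. Goller, arXiv:2606.13075.

[16] S. Hands and J.B. Kogut, Nucl. Phys. B 520 (1998) 382.

[17] N. Kawamoto and J. Smit, Nucl. Phys. B 192 (1981) 100.

[18] K. Osterwalder and E. Seiler, Ann. Phys. 110 (1978) 440.

[19] F.J. Dyson, E.H. Lieb and B. Simon, J. Stat. Phys. 18 (1978) 335.

[20] S.R. Finch, *Mathematical Constants* (Cambridge University Press, 2003), Sec. 5.9.

[21] J. Bricmont, J.-R. Fontaine, J.L. Lebowitz, E.H. Lieb and T. Spencer, Commun. Math. Phys. 78 (1981) 545.

[22] A. Giuliani and S. Ott, arXiv:2302.07299.

[23] J. Gasser and H. Leutwyler, Phys. Lett. B 184 (1987) 83.

[24] A. Hasenfratz and T. Neuhaus, Phys. Lett. B 220 (1989) 435; V. Ayyar and S. Chandrasekharan, Phys. Rev. D 91 (2015) 065035.

[25] R.B. Griffiths, Phys. Rev. 152 (1966) 240.
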